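\documentclass[a4paper]{amsart}
\usepackage[english]{babel}
\usepackage{amsfonts,amssymb}
\usepackage[bookmarks=false]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{scholium}{Scholium}
\newtheorem*{note}{Note}
\numberwithin{equation}{section}
\newcommand{\NN}{\mathbf N}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\RR}{\mathbf R}
\newcommand{\CC}{\mathbf C}
\newcommand{\FF}{\mathbf F}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\GL}{\mathbf{GL}}
\def\lra{\longrightarrow}
\def\hb{{\rm H}_{\rm b}}
\def\hh{{\rm H}}
\def\KK{{\rm K}}
\def\EE{{\rm E}}
\def\lft{\ell^\infty}
\def\ct{$(\mathrm{T})$}
\def\cu{$(\mathrm{U})$}
\def\bu{\bullet}

\begin{document}
\title[Real bounded cohomology of linear groups]{The real bounded cohomology of linear groups over commutative rings}
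\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the abstract group $\SL_d(K)$ has no bounded cohomology with trivial real coefficients in degrees $1,\ldots,d-1$, for every field $K$ of positive characteristic. A similar range holds over all commutative rings of positive characteristic and finite stable rank. In characteristic zero, we show that bounded characteristic classes in this range are detected over the algebraic numbers.
\end{abstract}
\maketitle

\section{Introduction}

Rings are commutative and unital. Groups carry no topology, even when they consist of matrices over a local field. Coefficients are \emph{trivial and real} unless displayed.

\bigskip

In degrees that are small compared to $d$, the homology of $\GL_d(A)$ is governed by the algebraic K-theory of the ring $A$, see~\cite{vdK},\cite{Weibel}. For general fields, the picture rests on two expectations. \textbf{(i)}~In positive characteristic, \emph{everything should come from tori}: the Beilinson--Parshin conjecture predicts that rational K-theory is spanned by symbols (see~\cite{Geisser}). \textbf{(ii)}~In characteristic zero, an essential part should be \emph{rigid}, that is, already defined over the algebraic numbers. For algebraically closed fields, Suslin~\cite{Suslin} proved rigidity with finite coefficients, and the rigidity conjecture asserts it for the indecomposable part of $\KK_3$.

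\medskip

We prove counterparts of both statements for \emph{bounded cohomology}~$\hb^\bu$. We refer to~\cite{Gromov},\cite{MonodBook} for background.

Over local fields, Monod~\cite{Monod07} proved vanishing up to the rank for unitary representations without invariant vectors; he later doubled the range~\cite{Monod10}. With trivial coefficients, he showed that algebraic groups over non-Archimedean local fields have no \emph{continuous} bounded cohomology, and deduced vanishing for $S$-arithmetic groups in positive characteristic below twice the total rank~\cite{Monod24} (see~\cite{Bucher-Monod} for $\SL_2$). These proofs need a locally compact group and a lattice in it. Over an arbitrary ring of finite stable rank, Kastenholz and Sroka~\cite{Kastenholz-Sroka} proved that $\hb^q(\GL_d(A))$ stabilises once $d$ exceeds roughly $2q$. This leaves open what the stable value is. We know of no computation above degree three for fields such as $\FF_p(x,y)$ or $\FF_p((x))$. Our first result solves this problem in positive characteristic.

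\begin{theorem}
\label{thm:van}%
Let $A$ be a field of positive characteristic. Then
$$\hb^q(\SL_d(A))=\hb^q(\GL_d(A))=0 \kern1cm\text{for all \ $0< q \leq d-1$.}$$
If $A$ is any ring of positive characteristic and of finite stable rank $s$, the same holds for all \ $0<q\leq d-s-1$.
\end{theorem}

Noetherian rings of Krull dimension $\delta$ have $s\leq\delta+1$ by~\cite{Bass}. Thus the theorem applies to every finitely generated ring of positive characteristic. Without any finiteness assumption, we still have:

\begin{theorem}
\label{thm:all}%
Let $A$ be any ring of positive characteristic and $q,n\geq1$. Then the restriction
$$\hb^q(\GL_N(A)) \lra \hb^q(\GL_n(A))$$
is zero for all \ $N\geq q(n^2+1)+3$.
\end{theorem}

In characteristic zero there are the Borel classes $\beta_j\in\hh^{2j-1}(\GL(\CC))$, $j\geq2$, where $\GL=\bigcup_n\GL_n$. Dupont's conjecture~\cite{Dupont} asserts that they are bounded on each $\GL_d(\CC)$; for $j=2$ see~\cite{BBI}. We prove a converse. Recall that a homology class has $\ell^1$-seminorm zero if and only if all bounded classes vanish on it~\cite{Gromov}.

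\begin{theorem}
\label{thm:rig}%
Let $K$ be a field of characteristic zero, $k$ its subfield of algebraic numbers and $z\in\hh_q(\GL_d(K))$ with \ $0<q\leq d-1$.

\smallskip
\noindent
(i) The class $z$ is the sum of a class coming from $\GL_d(k)$ and a class of seminorm zero.

\smallskip
\noindent
(ii) Suppose $K\subseteq\CC$. If $z$ is annihilated by all products of classes $\sigma^*\beta_j$, where $\sigma$ ranges over the embeddings $K\to\CC$, then $z$ has seminorm zero.
\end{theorem}

All three results use the stability statement of Theorem~\ref{thm:st} below, which improves the range of~\cite{Kastenholz-Sroka} to slope one for commutative rings. Its proof uses the method of~\cite{Monod07} and~\cite{Monod04}: a double complex built on tuples of points in projective space, whose stabilisers are simplified by discarding an amenable radical. In~\cite{Monod07}, Moore's theorem then makes the resulting terms vanish. That step has no analogue for trivial coefficients, and we use the Frobenius endomorphism instead.

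\begin{scholium}
Hiller~\cite{Hiller} and Kratzer~\cite{Kratzer} showed that Frobenius acts on K-theory as the Adams operation $\psi^p$, whose eigenvalues are powers of $p$. No endomorphism can expand a bounded cochain, so the same identity in bounded cohomology forces vanishing. To obtain the identity we discard an amenable radical a second time, since representations in characteristic $p$ need not be semisimple.
\end{scholium}

The assumption on the characteristic cannot be dropped from Theorem~\ref{thm:van}, even for $\QQ_p$. Indeed, this field embeds in $\CC$ and contains an imaginary quadratic field, on which $\beta_2$ is non-zero. Two questions are not answered here: whether Theorem~\ref{thm:van} holds for fields in all degrees, and what the kernel of $\hb^q\to\hh^q$ is in characteristic zero.

\section{General setting}

We use three standard facts. Inner automorphisms act trivially on bounded cohomology. For $Q<G$, restriction and evaluation at the trivial coset identify $\hb^\bu(G,\lft(G/Q))$ with $\hb^\bu(Q)$ (\cite[10.1.3]{MonodBook}). A surjection with amenable kernel induces an isomorphism on $\hb^\bu$ (\cite[8.5.3]{MonodBook}).

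Let $A$ be a ring. A \emph{frame} of length $i$ in $A^n$ is a sequence of lines $(Av_1,\ldots,Av_i)$, where $v_1,\ldots,v_i$ is a basis of a direct summand. Let $X_n^i$ be the set of these frames, $X_n^0$ being a point. The alternating sum $\partial$ of the maps omitting one line turns $\RR X_n^\bu$ into a chain complex, which we endow with $\ell^1$-norms. For an integer $t\geq1$, consider the following conditions, required for all $n$:

\medskip

\begin{itemize}
\item[\ct] The group $\GL_n(A)$ is transitive on $X_n^i$ for $i\leq n-t+1$.

\item[\cu] There are bounded linear maps $h:\RR X_n^i\to\RR X_n^{i+1}$ for $i\leq n-t$ with $\partial h+h\partial=\mathrm{Id}$ in these degrees.
\end{itemize}

\smallskip

\noindent
The letters stand for transitivity and uniform acyclicity.

\begin{theorem}
\label{thm:st}%
Assume \ct\ and \cu, and let $q\leq d-t$. Then both restriction maps below are isomorphisms:

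\smallskip
\noindent
(i) $\hb^q(\GL_{d+1}(A))\to\hb^q(\GL_d(A))$,

\smallskip
\noindent
(ii) $\hb^q(\GL_d(A))\to\hb^q(\SL_d(A))$.
\end{theorem}

\begin{example}
\label{exo:rings}%
The conditions hold with $t=1$ if $A$ is a field, and with $t=s+1$ if $A$ has stable rank at most $s$.

For fields \ct\ is clear. In general, it follows by induction on $i$ from the transitivity of $\GL_m(A)$ on unimodular vectors for $m\geq s+1$ (\cite{Bass}).

We check \cu\ in degrees $i\leq n-s$; this suffices since fields have $s=1$. Let $U^i(A)$ be the set of sequences $(v_1,\ldots,v_i)$ as above. By van der Kallen's theorem~\cite[2.6]{vdK}, the complex $\ZZ U^\bu(A)$ is exact in degrees $i\leq n-s$. We claim that, in these degrees, integral cycles of bounded norm have integral fillings of bounded norm.

If not, there are cycles $z_\nu=\sum_{a=1}^{b}\varepsilon_a\sigma_{a,\nu}$, $\nu\in\NN$, with $\varepsilon_a=\pm1$, whose minimal filling norms tend to infinity. Passing to a subsequence, we have arranged that $b$, the signs and the equalities between faces of the $\sigma_{a,\nu}$ do not depend on $\nu$. The ring $A^\NN$ also has stable rank at most $s$, and $U^i(A^\NN)=U^i(A)^\NN$. The chain $\sum_a\varepsilon_a(\sigma_{a,\nu})_\nu$ is a cycle over $A^\NN$, hence a boundary. Projecting a filling to each coordinate contradicts the choice of the $z_\nu$.

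Now define $h$ on $\ZZ U^\bu(A)$ by induction on the degree, letting $h\sigma$ be a filling of minimal norm of the cycle $\sigma-h\partial\sigma$. It is bounded by the claim. Choosing a generator of every line exhibits $X_n^\bu$ as a retract of $U^\bu(A)$, whence~\cu. (Compare the support control of~\cite{Monod24}, and the acyclicity results of~\cite{Kastenholz-Sroka}.)
\end{example}

A \emph{stable class} of degree $q>0$ is a sequence $c=(c_n)$ of classes $c_n\in\hb^q(\GL_n(A))$ compatible with restriction. By Theorem~\ref{thm:st}, every class on $\GL_d(A)$ with $q\leq d-t$ belongs to a unique stable class. For a homomorphism $\rho:\Gamma\to\GL_n(A)$ we write $c(\rho)=\rho^*c_n$. This class is unchanged if we conjugate $\rho$ or add a trivial summand to it. We shall need the following familiar substitute for the K\"unneth formula.

\begin{lemma}
\label{lem:prod}%
Let $q>0$ and let $\Gamma,\Delta$ be groups with $\hb^j(\Delta)=0$ for $0<j<q$. Then every $\alpha\in\hb^q(\Gamma\times\Delta)$ is the sum of the pull-backs of its restrictions to the two factors.
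\end{lemma}

\begin{proof}
After subtracting a pull-back, we can assume that $\alpha$ vanishes on $\Delta$. The double complex $\lft(\Gamma^{i+1}\times\Delta^{j+1})^{\Gamma\times\Delta}$ computes $\hb^\bu(\Gamma\times\Delta)$. Its cohomology in the direction of $\Delta$ is $\hb^j(\Delta,\lft(\Gamma^i))$, with trivial action on the coefficients. This vanishes for $0<j<q$: by the open mapping theorem, real bounded $j$-cocycles on $\Delta$ have primitives of proportional norm, and we choose one in each coordinate. The edge maps therefore form an exact sequence
$$\hb^q(\Gamma)\lra\hb^q(\Gamma\times\Delta)\lra\hb^q(\Delta).$$
Thus $\alpha$ is pulled back from a class on $\Gamma$, which must be its restriction.
\end{proof}

\begin{lemma}
\label{lem:der}%
Suppose that $\hb^j(\GL_n(A))=0$ for $0<j<q$ and all large $n$. Let $c$ be a stable class of degree $q$, and let $\rho',\rho''$ be homomorphisms from a group $\Gamma$ to $\GL_a(A)$ and $\GL_b(A)$.

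\smallskip
\noindent
(i) If $\rho$ is block triangular with diagonal blocks $\rho',\rho''$, then $c(\rho)=c(\rho')+c(\rho'')$.

\smallskip
\noindent
(ii) We have $c(\rho'\otimes\rho'')=b\,c(\rho')+a\,c(\rho'')$.
\end{lemma}

\begin{proof}
The block triangular group maps onto $\GL_a(A)\times\GL_b(A)$ with abelian kernel. Hence the restriction of $c_{a+b}$ to it is pulled back from its restriction to the block diagonal subgroup. This reduces (i) to the case $\rho=\rho'\oplus\rho''$. Adding trivial summands to $\rho''$, we can assume that $b$ is large. Then Lemma~\ref{lem:prod} applies to $\GL_a(A)\times\GL_b(A)$ and gives~(i).

By (i), adding a trivial line to $\rho''$ adds $c(\rho')$ to both sides of (ii). So we can again take $b$ large. Apply Lemma~\ref{lem:prod} to the pull-back of $c_{ab}$ under the tensor product $\GL_a(A)\times\GL_b(A)\to\GL_{ab}(A)$. By (i), its restrictions to the factors are $b\,c_a$ and $a\,c_b$.
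\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:van}]
Assume first that $pA=0$ for a prime $p$. By Theorem~\ref{thm:st} and Example~\ref{exo:rings}, it suffices to show that every stable class $c$ of degree $q>0$ is zero. We argue by induction on $q$, so that Lemma~\ref{lem:der} is available. Fix $n$.

An algebraic representation $\rho$ of the group scheme $\GL_n$ over $\FF_p$ defines a homomorphism on $A$-points, hence a class $c(\rho)\in\hb^q(\GL_n(A))$. By Lemma~\ref{lem:der}(i), this class depends only on the composition factors of $\rho$. These are determined by the character of $\rho$, that is, by its weights on the diagonal torus~\cite{Serre}. Let $\Lambda$ be the ring of symmetric polynomials in $\ZZ[x_1,\ldots,x_n]$. It is generated by the characters of the exterior powers of the standard representation. We thus obtain an additive map
$$\theta:\Lambda\lra\hb^q(\GL_n(A)),\kern1cm \theta(1)=0,\kern.5cm\theta(x_1+\cdots+x_n)=c_n.$$
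Put $u_i=x_i-1$ and let $\gamma_r$ be the $r$-th elementary symmetric polynomial in the $u_i$. Then $\Lambda=\ZZ[\gamma_1,\ldots,\gamma_n]$, and $I=(\gamma_1,\ldots,\gamma_n)$ is the ideal of virtual characters of dimension zero. Lemma~\ref{lem:der}(ii) extends bilinearly to virtual characters and shows that $\theta(I^2)=0$.

Let $F$ be the endomorphism of $\GL_n(A)$ raising all entries to the $p$-th power, and let $\psi$ be the endomorphism of $\Lambda$ given by $x_i\mapsto x_i^p$. If $\rho$ has character $\chi$, then its composition with Frobenius has character $\psi\chi$. Therefore
$$\theta\circ\psi=F^*\circ\theta.$$
Since $\psi u_i=(1+u_i)^p-1$, the difference $\psi\gamma_r-p^r\gamma_r$ is a sum of homogeneous symmetric polynomials in the $u_i$ of degrees $l>r$. Modulo $I^2$, such a polynomial is a multiple of $\gamma_l$ if $l\leq n$ and is zero otherwise. It follows that
\begin{equation}
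\label{eq:frob}%
(F^*-p^r)\,\theta(\gamma_r)\ \in\ \sum_{r<l\leq n}\ZZ\,\theta(\gamma_l)\kern1cm(1\leq r\leq n).
\end{equation}
On bounded cochains, $F^*$ has norm at most one and commutes with the differential. As $p^r>1$, a Neumann series provides an inverse of $F^*-p^r$ which also commutes with the differential. Hence $F^*-p^r$ is invertible on $\hb^q(\GL_n(A))$. Descending induction in~\eqref{eq:frob} now gives $\theta(\gamma_r)=0$ for all $r$. In particular $c_n=\theta(\gamma_1)=0$.

A general ring of positive characteristic is a finite product of rings $A_i$, in each of which some prime $p_i$ is nilpotent. The map $\GL_d(A_i)\to\GL_d(A_i/p_iA_i)$ is onto with nilpotent kernel, and the stable rank does not increase in quotients. The statement for $\GL_d(A)$ thus follows from the first case and Lemma~\ref{lem:prod}. Theorem~\ref{thm:st}(ii) gives it for $\SL_d(A)$.
\end{proof}

The passage to arbitrary rings is by acyclic models.

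\begin{proof}[Proof of Theorem~\ref{thm:all}]
Let $m$ be the characteristic of $A$. For $1\leq j\leq q$, let $A_j$ be the coordinate ring of $(\GL_n)^j$ over $\ZZ/m$. It is Noetherian of dimension $jn^2$, so its stable rank is at most $qn^2+1$. By Theorem~\ref{thm:van}, the group $\GL_N(A_j)$ has no bounded cohomology in degrees $1,\ldots,q+1$.

Consequently, every $\ell^1$-cycle of degree $j$ in its inhomogeneous bar complex bounds an $\ell^1$-chain (compare~\cite{Matsumoto-Morita}). Indeed, the boundaries are closed by the closed range theorem and the vanishing in degree $j+1$. They are dense among the cycles by Hahn--Banach and the vanishing in degree $j$.

Let $\iota$ be the chain map induced by $\GL_n\to\GL_N$. We construct bounded maps $h_j$ on $\ell^1$-chains, natural in the $\ZZ/m$-algebra, with $h_0=0$ and $\iota=\partial h_j+h_{j-1}\partial$ in degrees $1\leq j\leq q$. Let $\sigma_j\in\GL_n(A_j)^j$ be the universal $j$-simplex. Given $h_{j-1}$, the chain $\iota\sigma_j-h_{j-1}\partial\sigma_j$ is a cycle, hence the boundary of some $\ell^1$-chain $w_j$. Any $j$-simplex $\sigma$ over a $\ZZ/m$-algebra is the image of $\sigma_j$ under a unique ring homomorphism. Define $h_j\sigma$ as the image of $w_j$; it has norm at most $\|w_j\|$.

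If now $f$ is a bounded $q$-cocycle on $\GL_N(A)$, then $f\circ h_{q-1}$ is a bounded primitive of its restriction to $\GL_n(A)$.
\end{proof}

Finally, we adapt Suslin's rigidity argument~\cite{Suslin}. He uses that Jacobians are divisible. We use instead that all their points are represented by divisors of bounded size.

\begin{proof}[Proof of Theorem~\ref{thm:rig}]
Under block sum, $H=\hh_\bu(\GL(K))$ is the free graded-commutative algebra on the spaces $\KK_j(K)\otimes\RR$, $j\geq1$, which form its primitive elements~\cite{Milnor-Moore},\cite{Weibel}. Call $w\in H$ \emph{negligible} if there are $n$ and $C$ such that every multiple $Nw$, $N\in\NN$, is represented by a cycle on $\GL_n(K)$ of norm at most $C$. Negligible classes form an ideal, because the product is given by the shuffle map, which is bounded in each degree. Stable classes can be evaluated on $H$, and they vanish on negligible classes. All of $\KK_1(K)$ is negligible, since $N[u]=[u^N]$.

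Let $\zeta\in\KK_j(K)$ with $j\geq2$. We show that it lies in the image of $\KK_j(k)\otimes\RR$ modulo a negligible class. It comes from some $\zeta_A\in\KK_j(A)$, where $A\subseteq K$ is a finitely generated $k$-algebra, and we can assume $A\neq k$. Choose a $k$-homomorphism $\eta:A\to k'$ to a finite extension $k'\subseteq\overline K$ of $k$. Since $k$ is algebraically closed in $K$, the variety $\operatorname{Spec}(A\otimes_k\overline K)$ is irreducible. Any two of its points lie on an irreducible curve~\cite[\S6]{Mumford}. Normalising, we obtain:
\begin{itemize}
\item a finite extension $L$ of $Kk'$;
\item a smooth, geometrically connected affine curve $Y$ over $L$ with a $k$-morphism $Y\to\operatorname{Spec}A$;
\item points $x,y\in Y(L)$ inducing the inclusion $A\to L$ and the map $\eta$ respectively.
\end{itemize}

For a closed point $v$ of $Y$, let $\zeta(v)\in\KK_j(K)$ be the transfer to $K$ of the image of $\zeta_A$ in $\KK_j(L(v))$. Extend this additively to divisors. We have $\zeta(x)=[L:K]\,\zeta$. Moreover $\zeta(y)$ comes from $\KK_j(k)$, since $Kk'=K\otimes_kk'$. It remains to see that $\zeta(x)-\zeta(y)$ is negligible.

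Let $\overline Y$ be the smooth completion of $Y$, let $g$ be its genus and put $S=\overline Y\setminus Y$. If a rational function $f$ equals $1$ on $S$, then
\begin{equation}
\label{eq:rec}%
\zeta(\operatorname{div}f)=0.
\end{equation}
Indeed, consider $\{f\}\cdot\zeta_A\in\KK_{j+1}(L(Y))$. Its residue at $v\in Y$ is, up to a fixed sign, $\operatorname{ord}_v(f)$ times the image of $\zeta_A$. Its residues on $S$ vanish. Weil reciprocity~\cite[V.6.12]{Weibel} states that the transfers to $L$ of all residues add up to zero, whence~\eqref{eq:rec}.

Fix $e\geq 2g+\deg S$ and put $D_N=N(x-y)+ey$. By Riemann--Roch, $\hh^1(\overline Y,\mathcal O(D_N-S))=0$. Hence some section $f$ of $\mathcal O(D_N)$ equals $1$ on $S$. Then $D'_N=D_N+\operatorname{div}f$ is an effective divisor of degree $e$ on $Y$, and~\eqref{eq:rec} gives
$$N\big(\zeta(x)-\zeta(y)\big)=\zeta(D'_N)-e\,\zeta(y).$$
The right hand side is a sum of at most $2e$ terms $\pm\zeta(v)$ with $[L(v):L]\leq e$. Represent $\zeta_A$ by a cycle of norm $C$ on some $\GL_n(A)$. Transfers are induced by restriction of scalars, so each of these terms is represented by a cycle of norm at most $C$ on $\GL_{ne[L:K]}(K)$. These bounds do not depend on $N$, as required.

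Let $J\subseteq H$ be the ideal generated by $\KK_1(K)$ and by all the differences $\zeta(x)-\zeta(y)$ just constructed. Let $H_0$ be the image of the subalgebra of $\hh_\bu(\GL(k))$ generated by the $\KK_j(k)$ with $j\geq2$. We have shown that $J$ is negligible and that $H=H_0+J$. Decompose the image of $z$ accordingly as $z_0+w$. By homological stability for infinite fields~\cite{Nesterenko-Suslin}, $z_0$ lifts to a class $z_0'$ in $\hh_q(\GL_d(k))$. Every bounded class of degree $q$ on $\GL_d(K)$ belongs to a stable class by Theorem~\ref{thm:st}, so it vanishes on $z-z_0'$. This proves~(i).

For (ii), fix $\sigma:K\to\CC$. The transfer from $L$ to $K$ followed by $\sigma$ is the sum of the maps induced by the extensions $\tau:L\to\CC$ of $\sigma$. For each $\tau$, the points $x$ and $y$ lie on a connected complex curve. Borel classes of degree at least three are constant under deformations of a representation~\cite{Cheeger-Simons},\cite{Reznikov}. Thus all $\sigma^*\beta_j$ vanish on the generators of $J$. These generators and the Borel classes are primitive, so all products of the $\sigma^*\beta_j$ vanish on $J$. By assumption they then vanish on $z_0$.

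Every embedding $k\to\CC$ extends to $K$. By Borel's theorem~\cite{Borel}, the Borel classes at all these embeddings separate the points of $\KK_j(k)\otimes\RR$ for $j\geq2$; in particular this space is zero for even $j$. Their products therefore separate the points of the exterior algebra generated by these spaces. Hence $z_0=0$, and $z$ is annihilated by all bounded classes.
\end{proof}

\section{Proof of Theorem~\ref{thm:st}}

Write $G_n=\GL_n(A)$, fix $n$ and put $m=n-t$. We embed $G_{n-i}$ in $G_n$ using the last coordinates. All coordinate embeddings are conjugate and so induce the same restriction map. Consider the double complex
$$L^{i,j}=\lft\big(G_n^{j+1}\times X_n^i\big)^{G_n}\kern1cm(i,j\geq0).$$
Its first differential is the transpose of $\partial$. The second is $(-1)^i$ times the homogeneous differential on $G_n^{j+1}$. Filtering by $i$ gives a spectral sequence
$$\EE_1^{i,j}(n)=\hb^j\big(G_n,\lft(X_n^i)\big),\kern.7cm d_r:\EE_r^{i,j}(n)\lra\EE_r^{i+r,j-r+1}(n),$$
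which converges to the cohomology of the total complex.

\begin{note}
This is the double complex of~\cite{Monod07}, augmented and with frames in place of almost all tuples of points. The shift by two in Lemma~\ref{lem:deg} is due to Nesterenko and Suslin~\cite{Nesterenko-Suslin} in ordinary homology.
\end{note}

\begin{lemma}
\label{lem:tot}%
The total complex has no cohomology in degrees at most $m$.
\end{lemma}

\begin{proof}
Setting the first group variable equal to the identity identifies $L^{i,j}$ with $\lft(G_n^j\times X_n^i)$. The first differential then acts on the last variable only. By~\cu, the transpose of $h$ shows that $L^{\bu,j}$ is exact in degrees $i\leq m$ for every $j$.
\end{proof}

\begin{lemma}
\label{lem:E1}%
Let $i\leq m+1$. Restriction to $G_{n-i}$ and evaluation at a frame of length $i$ spanning $A^i\times0$ define an isomorphism $\EE_1^{i,j}(n)\cong\hb^j(G_{n-i})$, which does not depend on the frame. If $m\geq1$, then $d_1$ is the restriction map on $\EE_1^{0,j}(n)$ and is zero on $\EE_1^{1,j}(n)$.
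\end{lemma}

\begin{proof}
By~\ct, we have $X_n^i=G_n/Q$, where $Q$ is the stabiliser of the first $i$ coordinate lines. The projection of $Q$ to its lower right block is onto $G_{n-i}$, with solvable kernel, and is split by the inclusion of $G_{n-i}$. This gives the isomorphism for the coordinate frame.

Any other frame spanning $A^i\times0$ is obtained from it by an element centralising $G_{n-i}$. As inner automorphisms act trivially, it induces the same map.

The statement on $\EE_1^{0,j}(n)$ is clear. On $\EE_1^{1,j}(n)$, the map $d_1$ is the difference of the evaluations at the first two coordinate lines, restricted to $G_{n-2}$. These lines are exchanged by a matrix centralising $G_{n-2}$, so the two evaluations agree.
\end{proof}

\begin{lemma}
\label{lem:deg}%
For $r\geq2$, every differential $d_r$ with target $\EE_r^{i,j}(n)$, $i\leq m+1$, is zero.
\end{lemma}

\begin{proof}
We use induction on $n$. There is nothing to prove unless $2\leq i\leq m+1$, in which case $n\geq2$. Write $A^n=A^2\oplus A^{n-2}$ and let $a,b,c$ be the lines in $A^2$ spanned by $(1,0)$, $(0,1)$ and $(1,1)$. For $f\in\lft(X_n^i)$ and $x\in X_{n-2}^{i-2}$, set
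$$(Sf)(x)=f(b,c,x)-f(a,c,x)+f(a,b,x),$$
and put $S=0$ for $i\leq1$. The chain $(b,c)-(a,c)+(a,b)$ is a cycle fixed by $G_{n-2}$. Together with restriction to $G_{n-2}$, the map $S$ therefore defines a morphism of double complexes, and hence maps
$$S:\EE_r^{i,j}(n)\lra\EE_r^{i-2,j}(n-2)$$
commuting with the differentials.

For $2\leq i\leq m+1$, Lemma~\ref{lem:E1} identifies both sides with $\hb^j(G_{n-i})$ when $r=1$. Each of the three evaluations induces the identity, so $S$ is the identity as well. It follows that $S$ is injective on $\EE_2^{i,j}(n)$ for these $i$. Indeed, suppose that $S\xi=d_1\upsilon'$. If $i=2$, then $\upsilon'=0$ and so $\xi=0$. If $i\geq3$, then $\upsilon'=S\upsilon$ for some $\upsilon$, and so $\xi=d_1\upsilon$.

Now use a second induction, on $r$. None of $d_2,\ldots,d_{r-1}$ hits column $i$ for $n$. No $d_l$ with $l\geq2$ hits column $i-2$ for $n-2$, since $i-2\leq(n-2)-t+1$. In both columns, $\EE_r$ is therefore a subspace of $\EE_2$, and $S$ is injective on $\EE_r^{i,j}(n)$. For any $\xi$ with $d_r\xi\in\EE_r^{i,j}(n)$ we have $Sd_r\xi=d_rS\xi=0$, whence $d_r\xi=0$.
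\end{proof}

If $i+j\leq m$, all higher differentials entering or leaving the position $(i,j)$ have their target in a column of index at most $m+1$. Lemmas~\ref{lem:tot} and~\ref{lem:deg} thus give $\EE_2^{i,j}(n)=0$. Take $n=d+1$, so that $q+1\leq m$. By Lemma~\ref{lem:E1}, the spaces $\EE_2^{0,q}(n)$ and $\EE_2^{1,q}(n)$ are the kernel and the cokernel of $\hb^q(G_{d+1})\to\hb^q(G_d)$. This proves part~(i). Part~(ii) is the case $n=d$ of the last lemma.

\begin{lemma}
The restriction $\hb^q(G_n)\to\hb^q(\SL_n(A))$ is an isomorphism for $q\leq m$.
\end{lemma}

\begin{proof}
Let $M^{i,j}$ be the space of $\SL_n(A)$-invariants in $\lft(G_n^{j+1}\times X_n^i)$. The first page of this double complex is $\hb^j(\SL_n(A),\lft(X_n^i))$. Its total cohomology vanishes in degrees at most $m$, by the proof of Lemma~\ref{lem:tot} applied to a set of representatives for the $\SL_n(A)$-orbits in $G_n^{j+1}$.

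Averaging with an invariant mean on the abelian group $G_n/\SL_n(A)$ gives a projection $M\to L$ which commutes with both differentials. Thus $M=L\oplus N$ as double complexes, and $N$ has no total cohomology in degrees at most $m$.

For $1\leq i\leq m+1$, the stabiliser $Q$ of Lemma~\ref{lem:E1} contains matrices of every unit determinant which act trivially on the lower right block. Hence $\SL_n(A)$ is transitive on $X_n^i$, and $Q\cap\SL_n(A)$ still maps onto $G_{n-i}$ with solvable kernel. The inclusion $L\to M$ is therefore an isomorphism on these columns of the first page. In other words, the first page of $N$ vanishes in the columns $1,\ldots,m+1$.

For $q\leq m$, its term at $(0,q)$ then survives to the limit, and so it is zero. This term is a complement to $\hb^q(G_n)$ in $\hb^q(\SL_n(A))$.
\end{proof}

\end{document}
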